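\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbS}{{\mathbb{S}}}
\newcommand{\bbH}{{\mathbb{H}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Om}{\Omega}
\newcommand{\dOm}{{\partial\Omega}}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\intr}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[The Levine--Weinberger Inequality on the Sphere]{Boundary Data Maps and the Levine--Weinberger Inequality on the Sphere}
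\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Neumann and Dirichlet eigenvalues of every convex domain in the unit sphere $\bbS^n$, $n\geq 2$, satisfy $\mu_{k+n}\leq\la_k$ for all $k$. This is the spherical form of the Euclidean inequalities of Payne and of Levine and Weinberger. To our knowledge, the largest index shift previously available on the sphere was $\lfloor (n+1)/2\rfloor$. We assume no smoothness, the shift $n$ is optimal, and equality occurs for some $k$ precisely when the domain is a lune of opening at least $\pi/2$.

The proof reads the difference of the two counting functions off the Dirichlet-to-Neumann map. A finite-dimensional compression of this map is controlled by a matrix built from the boundary data of one eigenfunction, and convexity gives this matrix a Perron--Frobenius property. Without convexity, we obtain Friedlander's inequality $\mu_{k+1}<\la_k$ for all Lipschitz domains in a cap of radius $\arctan((n+2)^{1/2})$, and for all but an explicit number of indices in any cap smaller than a hemisphere.
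\end{abstract}

\maketitle

{\scriptsize \tableofcontents}

\section{Introduction} \label{s1}

This paper compares the Neumann eigenvalues $0=\mu_1<\mu_2\leq\cdots$ and the Dirichlet eigenvalues $0<\la_1<\la_2\leq\cdots$ of a domain $\Om$ in the unit sphere $\bbS^n$. Our main result is that
\begin{equation} \label{1.1}
\mu_{k+n}\leq\la_k, \quad k\in\bbN,
\end{equation}
whenever $\Om$ is convex. We take the term boundary data map from Clark, Gesztesy, Nichols, and Zinchenko \cite[Sects.\ 4, 5]{CGNZ14}, where, as in this paper, the spectral shift between two boundary conditions is encoded in the map which converts one set of boundary data of a solution into the other. For Sturm--Liouville operators this boundary data map is a $2\times 2$ matrix. Here it acts in an infinite-dimensional space, and the task is to find a compression of it whose sign can be determined. For the Laplacian, the link between this map and the counting functions is due to Friedlander \cite{Fr91}.

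For smooth convex domains in $\bbR^n$, inequality \eqref{1.1} was proved by Payne \cite{Pa55} for $n=2$ and by Levine and Weinberger \cite{LW86} for all $n$. Friedlander \cite{Fr91} and Filonov \cite{Fi04} obtained
\begin{equation} \label{1.2}
\mu_{k+1}<\la_k, \quad k\in\bbN,
\end{equation}
without convexity. Recent Euclidean refinements can be found in \cite{Fi26}, \cite{FG24}, \cite{Ro25}, \cite{Ro26}, \cite{TZ26}, and results for surfaces such as the hyperbolic plane in \cite{HMZ}. Positive curvature changes the picture: as discussed by Mazzeo \cite{Ma91}, even $\mu_2\leq\la_1$ fails for spherical caps larger than a hemisphere. Ashbaugh and Levine \cite{AL97} proved $\mu_{k+1}\leq\la_k$ for smooth domains in $\bbS^n$ whose boundary has nonnegative mean curvature. Hsu and Wang \cite{HW01} proved this as well, and raised the index shift to $\lfloor (n+1)/2\rfloor$ for smooth convex domains. These results leave open whether the full Euclidean shift $n$ survives on the sphere. As far as we know, this was undecided even for $n=2$.

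The Euclidean proof uses the $n$ partial derivatives of a Dirichlet eigenfunction. On the sphere, translations have to be replaced by rotations, whose generators do not have constant length. This produces an indefinite boundary term which the curvature of the boundary does not control pointwise. The new step is to show that, after integration over the boundary, this term has the right sign on an $n$-dimensional space of generators. That space depends on the eigenfunction and is singled out by a Perron--Frobenius eigenvector.

The material is arranged as follows. Section \ref{s2} contains background on the boundary data map and the counting functions. In Section \ref{s3} we evaluate the map on infinitesimal rotations of an eigenfunction and introduce the boundary moment matrix. Its Perron--Frobenius property is the subject of Section \ref{s4}. Section \ref{s5} treats lunes explicitly and proves \eqref{1.1}, together with the description of the domains for which equality occurs (Theorem \ref{t5.2}). Section \ref{s6} drops convexity and proves \eqref{1.2} in explicit caps (Theorem \ref{t6.3}). We do not settle \eqref{1.2} for all nonconvex domains in a hemisphere. This question and the hyperbolic case are discussed in Section \ref{s7}. Appendix \ref{sA} supplies the version of the Perron--Frobenius theorem that we need.

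We close with our notation. All functions are real-valued. We regard $\bbS^n$ as a subset of $\bbR^{n+1}$ and tangent vectors as elements of $\bbR^{n+1}$, with scalar product $x\cdot y$. The symbols $\nabla$, $\dv$, $\Delta$ refer to the round metric. On $\dOm$, the surface measure is $dS$ and the outward unit normal, tangent to $\bbS^n$, is $\nu$. If $\dOm$ is smooth, $\II(Y,Z)=\nabla_Y\nu\cdot Z$ is its second fundamental form and $H=\tr \II$. The interior of a set $C$ is $\intr C$. Eigenvalues are repeated according to multiplicity, and we abbreviate
\begin{equation} \label{1.3}
E(\ell)=\ell(\ell+n-1), \quad \ell\geq 0, \qquad c_j=\binom{j+n-2}{n-2}, \quad j\in\bbN_0.
\end{equation}

\section{Basics on the Boundary Data Map and the Counting Functions} \label{s2}

The content of this section is known, and we include the short proof for completeness. Our standing assumption is the following.

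\begin{hypothesis} \label{h2.1}
Let $n\geq 2$, and let $\Om\subset\bbS^n$ be a nonempty, open, connected set with Lipschitz boundary such that $\overline\Om\neq\bbS^n$.
\end{hypothesis}

For $\la\in\bbR$ we introduce the form
\begin{equation} \label{2.1}
Q_\la(u,v)=\int_\Om(\nabla u\cdot\nabla v-\la uv), \quad Q_\la(u)=Q_\la(u,u), \quad u,v\in H^1(\Om),
\end{equation}
and the space of solutions of $-\Delta u=\la u$,
\begin{equation} \label{2.2}
\cN_\la=\big\{u\in H^1(\Om)\,\big|\,Q_\la(u,v)=0 \text{ for all } v\in H^1_0(\Om)\big\}.
\end{equation}
By Green's formula, $Q_\la(u)$ is the pairing of $\partial_\nu u$ with $u|_\dOm$ if $u\in\cN_\la$. The restriction of $Q_\la$ to $\cN_\la$ is therefore the quadratic form of the boundary data map $u|_\dOm\mapsto\partial_\nu u$. This form remains meaningful when $\la$ is a Dirichlet eigenvalue, which is the case we need. We denote by $\kappa(\la)$ the maximal dimension of a subspace of $\cN_\la$ on which $Q_\la$ is negative definite.

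\begin{theorem}[cf.\ \cite{AM12}, \cite{Fi04}, \cite{Fr91}, \cite{Sa08}] \label{t2.2}
Assume Hypothesis \ref{h2.1} and let $\la>0$. Then
\begin{equation} \label{2.3}
\#\{j\,|\,\mu_j<\la\}\geq\#\{j\,|\,\la_j\leq\la\}+\kappa(\la).
\end{equation}
In particular, if $\kappa(\la_k)\geq d$, then $\mu_{k+d}<\la_k$.
\end{theorem}
\begin{proof}
Let $V$ be the span of the Dirichlet eigenfunctions with eigenvalue at most $\la$, and let $U\subset\cN_\la$ be a subspace on which $Q_\la$ is negative definite. By \eqref{2.2}, $U\cap V=\{0\}$ and
\begin{equation} \label{2.4}
Q_\la(\psi+u)=Q_\la(\psi)+Q_\la(u)\leq 0, \quad \psi\in V,\ u\in U,
\end{equation}
with equality only if $u=0$.

Suppose that fewer than $\dim V+\dim U$ Neumann eigenvalues lie below $\la$. Then some $w=\psi+u\neq 0$ is orthogonal in $L^2(\Om)$ to all the corresponding eigenfunctions. Hence $Q_\la(w)\geq 0$, with equality only if $w$ is a Neumann eigenfunction for $\la$. By \eqref{2.4} equality holds and $w=\psi\in H^1_0(\Om)$. The extension of $w$ by zero is then a weak solution of $-\Delta w=\la w$ on $\bbS^n$. It is real analytic and vanishes on an open set, so $w=0$, a contradiction.
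\end{proof}

\section{The Boundary Data Map on Infinitesimal Rotations of an Eigenfunction} \label{s3}

A skew-symmetric $(n+1)\times(n+1)$ matrix $K$ defines the Killing field $X_K(x)=Kx$ on $\bbS^n$. As a differential operator, $X_K$ commutes with $\Delta$. The aim of this section is to estimate $Q_\la(X_K\phi)$ for a Dirichlet eigenfunction $\phi$.

Suppose that $\phi\in H^2(\Om)\cap H^1_0(\Om)$ and $-\Delta\phi=\la\phi$. Since the trace of $\phi$ vanishes, the trace of $\nabla\phi$ equals $(\partial_\nu\phi)\nu$ a.e.\ on $\dOm$. We define a finite measure on $\dOm$ and the \emph{boundary moment matrix} $P_\phi$ by
\begin{equation} \label{3.1}
dm_\phi=(\partial_\nu\phi)^2\,dS, \qquad P_\phi\, y=\int_\dOm(-\nu(x)\cdot y)\,x\,dm_\phi(x), \quad y\in\bbR^{n+1}.
\end{equation}
The next statement is a form of Rellich's identity.

\begin{lemma} \label{l3.1}
Assume Hypothesis \ref{h2.1} and let $\phi$ be as above. For a real $(n+1)\times(n+1)$ matrix $B$, put $Y(x)=Bx-(x\cdot Bx)x$. Then
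\begin{equation} \label{3.2}
-\tr(BP_\phi)=\int_\Om\Big[2\,\nabla\phi\cdot\nabla_{\nabla\phi}Y-\big(|\nabla\phi|^2-\la\phi^2\big)\dv Y\Big].
\end{equation}
In particular, $P_\phi$ is symmetric.
\end{lemma}
\begin{proof}
The integrand in \eqref{3.2} is the divergence of the $W^{1,1}$ vector field
\[
2(Y\cdot\nabla\phi)\nabla\phi-\big(|\nabla\phi|^2-\la\phi^2\big)Y.
\]
On $\dOm$ the normal component of this field is $(\partial_\nu\phi)^2\,\nu\cdot Bx$, whose integral is $-\tr(BP_\phi)$. If $B$ is skew-symmetric, then $Y$ is a Killing field and the integrand in \eqref{3.2} vanishes. Thus $\tr(BP_\phi)=0$ for all such $B$, that is, $P_\phi$ is symmetric.
\end{proof}

The following computation goes back to \cite{LW86} for translations. Rotations were used in the same way in \cite{AL97} and \cite{HW01}.

\begin{lemma} \label{l3.2}
Assume Hypothesis \ref{h2.1} with $\dOm$ smooth, and let $\phi$ be a Dirichlet eigenfunction with eigenvalue $\la$. Let $X$ be a Killing field, and write $X=X^\tau+f\nu$ on $\dOm$, with $X^\tau$ tangent to $\dOm$. Then $X\phi\in\cN_\la$ and
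\begin{equation} \label{3.3}
Q_\la(X\phi)=-\frac12\int_\dOm\Big[Hf^2+\II(X^\tau,X^\tau)-\frac12\,\partial_\nu|X|^2\Big]\,dm_\phi.
\end{equation}
In particular, if $\II\geq 0$, then
\begin{equation} \label{3.4}
Q_\la(X_K\phi)\leq-\tfrac12\tr\big(K^\top KP_\phi\big)
\end{equation}
for every skew-symmetric $K$.
\end{lemma}
\begin{proof}
The function $v=X\phi$ is smooth on $\overline\Om$ and solves $-\Delta v=\la v$. Put $g=\partial_\nu\phi$. Since $\phi=\Delta\phi=0$ on $\dOm$, one has there
\[
\nabla\phi=g\nu, \quad \nabla^2\phi(\nu,\nu)=-Hg, \quad \nabla^2\phi(X^\tau,\nu)=X^\tau g.
\]
Because $\nabla X$ is skew-symmetric, $\nabla_\nu X\cdot\nu=0$. Consequently, $v=fg$ and $\partial_\nu v=X^\tau g-Hfg$ on $\dOm$. Green's formula and an integration by parts on $\dOm$ give
\begin{equation} \label{3.5}
Q_\la(v)=\int_\dOm v\,\partial_\nu v\,dS=-\int_\dOm\Big[Hf^2+\frac12\dv_\dOm(fX^\tau)\Big]g^2\,dS.
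\end{equation}
Using the skew-symmetry of $\nabla X$ again, one obtains $\dv_\dOm X^\tau=-Hf$ and
\[
X^\tau f=\II(X^\tau,X^\tau)+\nabla_{X^\tau}X\cdot\nu, \qquad \nabla_{X^\tau}X\cdot\nu=-\nabla_\nu X\cdot X=-\tfrac12\,\partial_\nu|X|^2.
\]
Insertion into \eqref{3.5} proves \eqref{3.3}. Finally, $\frac12\partial_\nu|X_K|^2=\nu\cdot K^\top Kx$, and the integral of this function against $m_\phi$ is $-\tr(K^\top KP_\phi)$. This yields \eqref{3.4}.
\end{proof}

We now pass to convex domains without any regularity assumption.

\begin{hypothesis} \label{h3.3}
Let $n\geq 2$ and $\Om=\bbS^n\cap\intr C$, where $C\neq\bbR^{n+1}$ is a closed convex cone in $\bbR^{n+1}$ with nonempty interior.
\end{hypothesis}

Such an $\Om$ is called \emph{convex}. It satisfies Hypothesis \ref{h2.1} and lies in an open hemisphere. We call $\Om$ a \emph{lune} if $C$ is the intersection of at most two half-spaces. The opening angle of a lune belongs to $(0,\pi]$, the value $\pi$ corresponding to the hemisphere.

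\begin{theorem} \label{t3.4}
Assume Hypothesis \ref{h3.3}, let $k\in\bbN$, and put $\la=\la_k$. Then there is a Dirichlet eigenfunction $\phi\in H^2(\Om)\cap H^1_0(\Om)$ with eigenvalue $\la$ such that $X_K\phi\in\cN_\la$ and \eqref{3.4} holds for every skew-symmetric $K$.
\end{theorem}
\begin{proof}
We approximate from inside, as in the classical proof of $H^2$-regularity on convex domains \cite[Ch.\ 3]{Gr85}. Central projection maps an open hemisphere containing $\Om$ diffeomorphically onto $\bbR^n$. It takes great circles to lines and $\Om$ to an open convex set. Exhaust this set by an increasing sequence of bounded smooth convex domains, and denote their preimages by $\Om_j$. Each $\Om_j$ lies on one side of every great hypersphere tangent to $\partial\Om_j$, so that $\II\geq 0$ on $\partial\Om_j$.

By the min-max principle, $\la^{(j)}:=\la_k(\Om_j)\to\la$. Let $\phi_j$ be corresponding $L^2$-normalized eigenfunctions, extended by zero. A subsequence converges weakly in $H^1_0(\Om)$ and strongly in $L^2(\Om)$ to some $\phi$. Testing with $C_0^\infty(\Om)$ shows that $\phi$ is a normalized eigenfunction for $\la$. Since $\|\nabla\phi_j\|^2=\la^{(j)}\to\la=\|\nabla\phi\|^2$, the convergence is strong in $H^1_0(\Om)$. By \eqref{3.2}, applied in $\Om_j$, the matrices $P_{\phi_j}$ converge to the matrix $P$ for which $-\tr(BP)$ is the right-hand side of \eqref{3.2} for all $B$.

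Lemma \ref{l3.2} gives
\[
\int_{\Om_j}|\nabla X_K\phi_j|^2\leq\la^{(j)}\int_{\Om_j}(X_K\phi_j)^2-\tfrac12\tr\big(K^\top KP_{\phi_j}\big),
\]
and $X_K\phi_j\to X_K\phi$ in $L^2(\Om)$. Weak lower semicontinuity on each fixed $\Om_i$, followed by $i\to\infty$, shows that $X_K\phi\in H^1(\Om)$ and
\[
Q_\la(X_K\phi)\leq-\tfrac12\tr\big(K^\top KP\big).
\]
As $X_K$ commutes with $\Delta$, one has $X_K\phi\in\cN_\la$. The fields $X_K$ span every tangent space of $\bbS^n$, and hence $\phi\in H^2(\Om)$. Lemma \ref{l3.1} now applies in $\Om$ and identifies $P$ with $P_\phi$.
\end{proof}

\begin{remark} \label{r3.5}
Since $x\cdot\nu(x)=0$, the eigenvalues $p_0,\dots,p_n$ of $P_\phi$ have sum zero. With respect to a suitable basis of the skew-symmetric matrices, the quadratic form $K\mapsto\tr(K^\top KP_\phi)$ is diagonal with entries $p_i+p_j$, $i<j$. It is therefore indefinite unless it vanishes. It will have $n$ positive entries if the largest eigenvalue of $P_\phi$ exceeds the modulus of every negative one. We prove next that this is the case unless $\Om$ is a lune.
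\end{remark}

\section{The Perron--Frobenius Property of the Boundary Moment Matrix} \label{s4}

In this section $\phi\in H^2(\Om)\cap H^1_0(\Om)$ is a Dirichlet eigenfunction of a convex domain, and we write $m=m_\phi$ and $P=P_\phi$. Let $\Gamma$ be the set of points at which $\dOm$ is differentiable, so that $\dOm\setminus\Gamma$ has surface measure zero. For $x\in\Gamma$, the hyperplane $\nu(x)^\perp$ is the only supporting hyperplane of $C$ at $x$, and
\begin{equation} \label{4.1}
-\nu(x)\cdot y\geq 0, \quad x\in\Gamma,\ y\in C,
\end{equation}
with strict inequality for $y\in\intr C$. We first check that the measure $m$ sees the whole cone.

\begin{lemma} \label{l4.1}
Assume Hypothesis \ref{h3.3}, and let $\Gamma'\subset\Gamma$ have full $m$-measure. Then
\begin{equation} \label{4.2}
C=\big\{y\in\bbR^{n+1}\,\big|\,\nu(x)\cdot y\leq 0 \text{ for all } x\in\Gamma'\big\}.
\end{equation}
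\end{lemma}
\begin{proof}
Let $D$ be a small geodesic ball centered on $\dOm$. If $m(D\cap\dOm)=0$, then by Green's formula the extension of $\phi$ by zero solves $-\Delta\phi=\la\phi$ weakly in $D$. It vanishes on the nonempty open set $D\setminus\overline\Om$, so analyticity gives $\phi=0$, which is impossible. Thus $\Gamma'$ is dense in $\dOm$.

One inclusion in \eqref{4.2} is \eqref{4.1}. For the other, let $y\notin C$ and consider
\[
G=\{x\in\partial C\,|\,x-ty\in\intr C \text{ for some } t>0\}.
\]
This set is relatively open in $\partial C$ and invariant under positive scalings. It is nonempty, because a segment from $y$ to an interior point of $C$ meets $\partial C$. Since $0$ is not isolated in $\partial C$, the set $G$ meets $\dOm$, and hence it contains some $x\in\Gamma'$. Then $0>\nu(x)\cdot(x-ty)=-t\,\nu(x)\cdot y$, that is, $\nu(x)\cdot y>0$.
\end{proof}

\begin{theorem} \label{t4.2}
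Assume Hypothesis \ref{h3.3}, suppose that $\Om$ is not a lune, and put $\cL=C\cap(-C)$. Then the following hold: \\
$(i)$ $PC\subset C$ and $P\cL=\{0\}$. \\
$(ii)$ $P^2y\in\intr C$ for every $y\in C\setminus\cL$. \\
$(iii)$ The number $r=\|P\|$ is positive and is an eigenvalue of $P$, whereas $-r$ is not. In particular,
\begin{equation} \label{4.3}
a\cdot Pa+r|a|^2>0, \quad a\in\bbR^{n+1}\setminus\{0\}.
\end{equation}
\end{theorem}
\begin{proof}
\emph{Item $(i)$.} For $y\in C$, \eqref{3.1} and \eqref{4.1} express $Py$ as an integral of elements of $C$ with nonnegative weights. For $y\in\cL$, \eqref{4.1} applies to both $y$ and $-y$, so the weights vanish.

\emph{Item $(ii)$.} Fix $y\in C\setminus\cL$. The set $U=\{x\in\Gamma\,|\,\nu(x)\cdot y<0\}$ has positive $m$-measure, since otherwise Lemma \ref{l4.1} would give $-y\in C$. Suppose that $P^2y\notin\intr C$. By item $(i)$, $P^2y\in\partial C$, so there is a unit vector $z$ with $z\cdot w\geq 0$ for all $w\in C$ and
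\begin{equation} \label{4.4}
0=z\cdot P^2y=\int_\dOm\int_\dOm(z\cdot x')\,(-\nu(x')\cdot x)\,(-\nu(x)\cdot y)\,dm(x)\,dm(x').
\end{equation}
All three factors are nonnegative. Hence, for $m$-a.e.\ $x'$ with $z\cdot x'>0$,
\begin{equation} \label{4.5}
\nu(x')\cdot x=0 \quad \text{for $m$-a.e.\ } x\in U.
\end{equation}

Let $x'_1,x'_2\in\Gamma$ both satisfy \eqref{4.5}. If $\nu(x'_1)$ and $\nu(x'_2)$ were linearly independent, then $m$-almost all of $U$ would lie in a great sphere of dimension $n-2$. Such a sphere has $dS$-measure zero, in contradiction to $m(U)>0$. The relation $\nu(x'_1)=-\nu(x'_2)$ is excluded because $C$ has interior points. Thus $\nu$ is $m$-a.e.\ constant on $\{x'\in\Gamma\,|\,z\cdot x'>0\}$.

At a point $x'\in\Gamma$ with $z\cdot x'=0$, the hyperplane $z^\perp$ supports $C$, and therefore $\nu(x')=-z$. Altogether, $\nu$ takes at most two values on a set of full $m$-measure. By Lemma \ref{l4.1}, $\Om$ is a lune, contrary to our assumption.

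\emph{Item $(iii)$.} By Lemma \ref{l3.1} and item $(i)$, $P$ is symmetric and maps $\bbR^{n+1}$ into $W=\cL^\perp\neq\{0\}$. The cone $C_0=C\cap W$ satisfies $C=C_0+\cL$. It is closed and convex, has nonempty interior in $W$, and $C_0\cap(-C_0)=\{0\}$. By items $(i)$ and $(ii)$, Lemma \ref{lA.1} applies to $P|_W$. As $P$ vanishes on $\cL$, the assertion follows.
\end{proof}

\section{The Levine--Weinberger Inequality for Convex Spherical Domains} \label{s5}

The domains excluded in Theorem \ref{t4.2} are those we can handle by separation of variables.

\begin{example} \label{e5.1}
Let $\Om$ be a lune of opening $\alpha\in(0,\pi]$, and put $p=\pi/\alpha\geq 1$. After a rotation, its points are
\[
x=(s\cos\varphi,s\sin\varphi,y), \quad 0<\varphi<\alpha, \quad y\in\bbR^{n-1},\ |y|<1, \quad s=(1-|y|^2)^{1/2},
\]
and the volume element is $d\varphi\,dy$. For the Dirichlet problem let $w_i=s^{ip}\sin(ip\varphi)$, $i\geq 1$, and for the Neumann problem let $w_i=s^{ip}\cos(ip\varphi)$, $i\geq 0$. These are restrictions of homogeneous harmonic functions of the first two variables. Hence, for a homogeneous polynomial $h(y)$ of degree $j$,
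\begin{equation} \label{5.1}
-\Delta(w_ih)=E(ip+j)\,w_ih-w_i\,\Delta_yh,
\end{equation}
where $\Delta_y$ is the Euclidean Laplacian in $y$.

The functions $w_ih$ belong to $C^1(\overline\Om)$, satisfy the boundary condition, and have bounded Laplacian. Thus they lie in the domain of the respective operator. They span a dense subspace of $L^2(\Om)$, and \eqref{5.1} is triangular with respect to the degree of $h$. The homogeneous polynomials of degree $j$ in $y$ form a space of dimension $c_j$. The spectrum therefore consists of the numbers
\begin{equation} \label{5.2}
E(ip+j), \ \text{ each repeated $c_j$ times}, \quad j\geq 0,
\end{equation}
with $i\geq 1$ for the Dirichlet problem and $i\geq 0$ for the Neumann problem.

Write $\la_k=E(\ell)$, so that $\ell\geq p\geq 1$. The number of Neumann eigenvalues in $[0,\la_k]$ exceeds the number of Dirichlet eigenvalues in this interval by
\[
\sum_{j\leq\ell}c_j\geq c_0+c_1=n.
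\]
This proves $\mu_{k+n}\leq\la_k$ for all $k$.

If $p\leq 2$, the Neumann eigenvalues below $\la_1=E(p)$ have $i=0$ and $j\leq 1$. There are at most $n$ of them, and so $\mu_{n+1}=\la_1$.

If $p>2$, let $J=\{j\in\bbN_0\,|\,\ell-j\in p\bbN\}$. Then
\[
\#\{j\,|\,\mu_j<\la_k\}-\#\{j\,|\,\la_j\leq\la_k\}=\sum_{j<\ell,\ j\notin J}c_j.
\]
Since $\ell\geq p>2$, the two integers in $[\ell-2,\ell)$ are positive and do not belong to $J$. The sum is thus at least $2(n-1)\geq n$, and $\mu_{k+n}<\la_k$ for all $k$.

Finally, for the hemisphere, that is, for $p=1$, \eqref{5.2} gives
\begin{equation} \label{5.3}
\la_1=\mu_2=\dots=\mu_{n+1}=n, \qquad \mu_{n+2}=2(n+1).
\end{equation}
\end{example}

We can now prove the main result of this paper.

\begin{theorem} \label{t5.2}
Assume Hypothesis \ref{h3.3}. Then the following hold: \\
$(i)$ One has $\mu_{k+n}\leq\la_k$ for all $k\in\bbN$. \\
$(ii)$ If $\Om$ is a lune of opening at least $\pi/2$, then $\mu_{n+1}=\la_1$. For every other convex domain,
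\begin{equation} \label{5.4}
\mu_{k+n}<\la_k, \quad k\in\bbN.
\end{equation}
$(iii)$ In item $(i)$, the shift $n$ cannot be replaced by $n+1$.
\end{theorem}
\begin{proof}
Item $(iii)$ follows from \eqref{5.3}, and for lunes items $(i)$ and $(ii)$ were verified in Example \ref{e5.1}. Suppose that $\Om$ is not a lune. Fix $k$, put $\la=\la_k$, and choose $\phi$ as in Theorem \ref{t3.4}. By Theorem \ref{t4.2}\,$(iii)$ there is a unit vector $o$ with $P_\phi o=ro$, where $r=\|P_\phi\|$.

For $a$ in the $n$-dimensional space $o^\perp$, consider the skew-symmetric matrix
\[
K_a=oa^\top-ao^\top, \qquad K_a^\top K_a=aa^\top+|a|^2oo^\top.
\]
By Theorem \ref{t3.4} and \eqref{4.3}, $X_{K_a}\phi\in\cN_\la$ and
\begin{equation} \label{5.5}
Q_\la(X_{K_a}\phi)\leq-\tfrac12\big(a\cdot P_\phi a+r|a|^2\big)<0, \quad a\in o^\perp\setminus\{0\}.
\end{equation}
The linear map $a\mapsto X_{K_a}\phi$ is therefore injective, and $Q_\la$ is negative definite on its range. Hence $\kappa(\la_k)\geq n$, and Theorem \ref{t2.2} yields \eqref{5.4}.
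\end{proof}

\section{Friedlander's Inequality for Nonconvex Domains in a Cap} \label{s6}

Without convexity we evaluate the boundary data map on solutions that do not depend on $\Om$. In $\bbR^n$, Friedlander \cite{Fr91} used plane waves for this purpose. We sum over a family of solutions instead, an idea which Frank and Laptev \cite{FL10} used on the Heisenberg group. Every solution of $-\Delta u=\la u$ satisfies
\begin{equation} \label{6.1}
|\nabla u|^2-\la u^2=\tfrac12\Delta(u^2).
\end{equation}
It thus suffices to find finitely many solutions whose sum of squares is strictly superharmonic a.e.\ in $\Om$. We obtain them by truncating the addition theorem for Gegenbauer functions.

Fix $o\in\bbS^n$ and write $x=\cos(\te)\,o+\sin(\te)\,\omega$, with $\omega\in\bbS^{n-1}\subset o^\perp$. Given $\la>0$, define $M\in\bbN_0$ and positive numbers $\alpha_j$ by
\begin{equation} \label{6.2}
E(M)<\la\leq E(M+1), \qquad \alpha_j^2=\la-E(j), \quad 0\leq j\leq M.
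\end{equation}
Let $F$ be the solution of $(1-t^2)F''-ntF'+\la F=0$ on $(-1,1]$ which is analytic at $t=1$ and has $F(1)=1$. Differentiation gives
\begin{equation} \label{6.3}
(1-t^2)F^{(j+2)}-(n+2j)\,t\,F^{(j+1)}+\alpha_j^2F^{(j)}=0, \quad 0\leq j\leq M,
\end{equation}
and setting $t=1$ shows that $F^{(j)}(1)>0$ for $j\leq M+1$. Put
\[
R_j(\te)=(\alpha_0\cdots\alpha_{j-1})^{-1}\sin^j(\te)\,F^{(j)}(\cos\te), \quad 0\leq j\leq M+1.
\]
By this definition and \eqref{6.3}, for $0\leq j\leq M$,
\begin{equation} \label{6.4}
\begin{split}
R_j'&=j\cot(\te)R_j-\alpha_jR_{j+1}, \\
R_{j+1}'&=-(j+n-1)\cot(\te)R_{j+1}+\alpha_jR_j.
\end{split}
\end{equation}
Elimination of $R_{j+1}$ yields
\[
R_j''+(n-1)\cot(\te)R_j'-j(j+n-2)\sin^{-2}(\te)R_j+\la R_j=0.
\]

The spherical harmonics of degree $j$ on $\bbS^{n-1}$ form a space of dimension $d_j=c_j+c_{j-1}$, where $c_{-1}=0$. Choose a basis $\{Y_{j,i}\}$ which is orthonormal for the normalized measure, so that $\sum_iY_{j,i}^2=d_j$. The functions
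\[
u_{j,i}=R_j(\te)Y_{j,i}(\omega), \quad 0\leq j\leq M,\ 1\leq i\leq d_j,
\]
are smooth on $\bbS^n\setminus\{-o\}$ and solve $-\Delta u=\la u$ there.

\begin{lemma} \label{l6.1}
For $0<\te<\pi$,
\begin{equation} \label{6.5}
\sum_{j=0}^M\sum_{i=1}^{d_j}\big(|\nabla u_{j,i}|^2-\la u_{j,i}^2\big)=-c_M\alpha_M^2\big(R_M^2-R_{M+1}^2\big).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{6.1}, the left-hand side equals $\frac12\Delta\rho$, where $\rho=\sum_{j=0}^Md_jR_j^2$. Equation \eqref{6.4} offers two expressions for $R_j'$ if $j\geq 1$. We add them with weights $c_j$ and $c_{j-1}$. Since $jc_j=(j+n-2)c_{j-1}$, the terms containing $\cot(\te)$ cancel, and
\[
d_jR_j'=c_{j-1}\alpha_{j-1}R_{j-1}-c_j\alpha_jR_{j+1}.
\]
For $j=0$ this holds with the first term omitted. Multiplying by $R_j$ and summing, we obtain a telescoping sum,
\[
\tfrac12\rho'=-c_M\alpha_MR_MR_{M+1}.
\]
Now $\Delta\rho=\rho''+(n-1)\cot(\te)\rho'$, and by \eqref{6.4},
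\[
(R_MR_{M+1})'+(n-1)\cot(\te)R_MR_{M+1}=\alpha_M\big(R_M^2-R_{M+1}^2\big). \qedhere
\]
\end{proof}

\begin{lemma} \label{l6.2}
Put $b=(n+2M)^{1/2}$. Then
\begin{equation} \label{6.6}
0<R_{M+1}(\te)\leq b^{-1}\tan(\te)\,R_M(\te), \quad 0<\te<\pi/2.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{6.2}, $0<\alpha_M\leq b$, because $E(M+1)-E(M)=b^2$. Let $(0,\te_1)$ be the largest interval in $(0,\pi/2)$ with left endpoint $0$ on which $R_M>0$. On this interval $\eta=R_{M+1}/R_M$ satisfies
\begin{equation} \label{6.7}
\eta'=\alpha_M(1+\eta^2)-(b^2-1)\cot(\te)\,\eta, \quad \eta(0)=0,
\end{equation}
by \eqref{6.4}. Thus $\eta\sin^{b^2-1}(\te)$ is strictly increasing and $\eta>0$.

The function $\eta_0=b^{-1}\tan(\te)$ solves \eqref{6.7} with $\alpha_M$ replaced by $b$. Hence $\zeta=\eta-\eta_0$ obeys
\[
\zeta'\leq\big[\alpha_M(\eta+\eta_0)-(b^2-1)\cot(\te)\big]\zeta.
\]
It follows that $\zeta\,\sin^{b^2-1}(\te)\exp\big(-\alpha_M\int_0^\te(\eta+\eta_0)\big)$ is nonincreasing. It vanishes at $0$, and so $\eta\leq\eta_0$ on $(0,\te_1)$.

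If $\te_1<\pi/2$, then $R_M(\te_1)=0$, and the boundedness of $\eta$ forces $R_{M+1}(\te_1)=0$. This is impossible for a nontrivial solution of the linear system \eqref{6.4}.
\end{proof}

\begin{theorem} \label{t6.3}
Assume Hypothesis \ref{h2.1}, and suppose that $\Om$ is contained in an open geodesic ball of radius $\te_0<\pi/2$. Let $L\in\bbN$ satisfy $\tan^2(\te_0)\leq n+2L$. Then
\begin{equation} \label{6.8}
\mu_{k+1}<\la_k \quad \text{for all } k>\binom{L+n-2}{n}.
\end{equation}
In particular, if $\tan^2(\te_0)\leq n+2$, then $\mu_{k+1}<\la_k$ for all $k\in\bbN$.
\end{theorem}
\begin{proof}
Let $o$ be the center of the ball. By \eqref{5.2} with $p=1$, the number of Dirichlet eigenvalues of a hemisphere below $E(L)$ is
\[
\sum_{i\geq 1,\ j\geq 0,\ i+j\leq L-1}c_j=\binom{L+n-2}{n}.
\]
The closure of $\Om$ lies in an open hemisphere. Strict domain monotonicity of the Dirichlet eigenvalues therefore gives $\la_k>E(L)$ for $k$ as in \eqref{6.8}.

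For $\la=\la_k$, the integer in \eqref{6.2} then satisfies $M\geq L$. Thus $\tan(\te)<b$ on $\Om$, and Lemma \ref{l6.2} shows that $R_{M+1}^2<R_M^2$ on $\Om\setminus\{o\}$. Integrating \eqref{6.5} over $\Om$, we obtain
\[
\sum_{j,i}Q_\la(u_{j,i})<0.
\]
Each $u_{j,i}$ restricts to an element of $\cN_\la$, so $\kappa(\la_k)\geq 1$. Theorem \ref{t2.2} completes the proof.
\end{proof}

\section{A Brief Outlook on Hemispheres and Hyperbolic Space} \label{s7}

Two neighboring questions are not answered here. The first is whether $\mu_{k+1}\leq\la_k$ holds for every $k$ and every Lipschitz domain in a hemisphere. By Theorem \ref{t6.3}, a counterexample with large index would have to come close to the equator. The solutions of Section \ref{s6} do not decide the matter. Indeed, \eqref{6.6} is an equality for $\la=E(M+1)$, so the right-hand side of \eqref{6.5} can be positive near the equator.

The second question is whether \eqref{1.1} holds for all bounded convex domains in the hyperbolic space $\bbH^n$ of curvature $-1$, where Mazzeo \cite{Ma91} obtained the shift one. Our computation gives the following partial answer.

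\begin{remark} \label{r7.1}
Theorem \ref{t2.2} and identity \eqref{3.3} hold, with the same proofs, for smooth bounded domains in $\bbH^n$. The infinitesimal translations along the geodesics through a fixed point form an $n$-dimensional space of Killing fields. Each nonzero field $X$ in this space has $|X|=c\cosh(\delta)$, where $c>0$ and $\delta$ is the distance to its axis. Consequently, $\frac12\big|\nabla|X|^2\big|<|X|^2$. If all principal curvatures of $\dOm$ are at least $1$, then $Hf^2+\II(X^\tau,X^\tau)\geq|X|^2$, and the bracket in \eqref{3.3} is positive. Hence $\mu_{k+n}<\la_k$ for all $k$ on such domains. We have no proof under the weaker condition $\II\geq 0$.
\end{remark}

\appendix

\section{A Perron--Frobenius Theorem for Cones} \label{sA}

The following is a special case of the theory of Krein and Rutman \cite{KR48}. For symmetric operators it has a short proof.

\begin{lemma} \label{lA.1}
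Let $W\neq\{0\}$ be a finite-dimensional Euclidean space, and let $C_0\subset W$ be a closed convex cone with nonempty interior and $C_0\cap(-C_0)=\{0\}$. Suppose that $P$ is a symmetric operator in $W$ such that
\[
PC_0\subset C_0, \qquad P^2(C_0\setminus\{0\})\subset\intr C_0.
\]
Then $r=\|P\|$ is positive and is an eigenvalue of $P$, whereas $-r$ is not.
\end{lemma}
\begin{proof}
Since $0\notin\intr C_0$, one has $P\neq 0$. As $j\to\infty$, the operators $(P/r)^{2j}$ converge to the orthogonal projection $\Pi$ onto $W_1=\ker(P^2-r^2)\neq\{0\}$. Thus $\Pi C_0\subset C_0$. Because $C_0$ spans $W$, the cone $C_1=C_0\cap W_1$ is not $\{0\}$.

Every $y\in C_1\setminus\{0\}$ equals $r^{-2}P^2y$ and hence belongs to $\intr C_0$. The set $C_1\setminus\{0\}$ is therefore both open and closed in $W_1\setminus\{0\}$. If $\dim W_1\geq 2$, connectedness gives $C_1=W_1$, contradicting $C_0\cap(-C_0)=\{0\}$. So $W_1$ is spanned by one vector $y\in C_0$, and $Py=\pm ry$. Since $Py\in C_0$, the sign is positive.
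\end{proof}

\end{document}
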